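\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Marstrand's theorem for the Carnot--Carath\'eodory distance]{Marstrand's density theorem for the Carnot--Carath\'eodory distance on Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Radon measure on the Heisenberg group $\Hn$ can have positive and finite $\alpha$-density with respect to \textit{Carnot--Carath\'eodory} balls, on a set of positive measure, only if $\alpha$ is an integer. The measure then has a \textit{flat} tangent measure at almost every point of this set. Integrality was known for the Kor\'anyi distance, whose fourth power is a polynomial. Our proof tests a measure with exact volume growth against radial functions, and then moves the centre of these functions in the imaginary vertical direction.
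\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Given a Radon measure $\mu$ on a metric space and $\alpha>0$, the lower and upper $\alpha$-densities of $\mu$ at a point $x$ are
\[
\Theta_*^\alpha(\mu,x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{r^\alpha},\qquad
\Theta^{*\alpha}(\mu,x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^\alpha},
\]
where $B(x,r)$ is the closed ball. When they agree, their common value is denoted by $\Theta^\alpha(\mu,x)$. A theorem of Marstrand \cite{Mar} asserts that, in a Euclidean space, the relation $0<\Theta^\alpha(\mu,\cdot)<\infty$ can hold on a set of positive measure only if $\alpha$ is an integer. Preiss \cite{P} proved that $\mu$ is then rectifiable on that set. Both results rest on the study of \textit{$\alpha$-uniform measures}, that is, of Radon measures $\nu\neq0$ such that, for some $c>0$,
\begin{equation}\label{uniform}
\nu(B(x,r))=c\,r^\alpha,\qquad \forall x\in\spt\nu,\ r>0.
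\end{equation}

A bi-Lipschitz change of distance does not preserve the existence of a density, so these theorems have to be proved anew for each distance. In normed spaces, versions of Marstrand's theorem were obtained by Lorent \cite{Lo} for polytopes and $\alpha\leq2$, and by Del Nin and Merlo \cite{DM} in the plane.

The simplest non-commutative setting is the Heisenberg group $\Hn=\R^{2n}\times\R$, with the law
\[
(z,t)(z',t')=\big(z+z',\,t+t'+2\omega(z,z')\big),\qquad \omega(z,z')=\sum_{j=1}^n(z_jz'_{n+j}-z_{n+j}z_j').
\]
Here the theory has been developed for the \textit{Kor\'anyi distance}, induced by the gauge $(|z|^4+t^2)^{1/4}$. The results closest to ours are the following.

\medskip
\noindent\textbf{Statement 1.} (Chousionis and Tyson \cite{CT}) Marstrand's theorem holds on $\Hn$ with the Kor\'anyi distance.

\medskip
\noindent\textbf{Statement 2.} (Merlo \cite{Me}; Chousionis, Magnani and Tyson \cite{CMT}) For the Kor\'anyi distance, a measure with positive and finite $(2n+1)$-density has only flat tangent measures almost everywhere, and all uniform measures on $\mathbb H^1$ are flat.

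\medskip
Julia and Merlo \cite{JM} treated sets of unit Hausdorff density in homogeneous groups, for a specially constructed class of distances.

Statement 1 depends on the fact that $|z|^4+t^2$ is a polynomial. By an argument of Kirchheim and Preiss \cite{KP}, the support of a uniform measure is then an analytic variety. It is pointed out in \cite{CT} that one does not know for which distances Marstrand's theorem is valid. To our knowledge, the question has remained open, even on $\mathbb H^1$, for the canonical geodesic distance of the group, the \textit{Carnot--Carath\'eodory distance} $d$. This distance is given by a transcendental equation. It is also singular along the whole centre $Z=\{0\}\times\R$, since for $t\ne0$
\[
d\big(0,(z,t)\big)=\sqrt{\pi|t|}-|z|+O(|z|^2)\quad\text{as }z\to0 .
\]
Thus the argument of \cite{KP} is not available.

The purpose of this paper is to settle this question for every $n$. From now on, all balls and densities on $\Hn$ refer to $d$. Let $\delta_r(z,t)=(rz,r^2t)$, and put
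\[
\mu_{x,r}(S):=r^{-\alpha}\mu\big(x\,\delta_r(S)\big),\qquad S\subset \Hn .
\]
The set $\Tan_\alpha(\mu,x)$ of \textit{tangent measures} consists of the weak limits of $\mu_{x,r_j}$ along sequences $r_j\to0$. A measure is \textit{flat} if it is a Haar measure of a homogeneous subgroup. These subgroups are $V\times\R$, where $V\subset\R^{2n}$ is any linear subspace, and $V\times\{0\}$, where $V$ is isotropic, i.e., $\omega|_{V\times V}=0$.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq1$, $\alpha>0$, and let $\mu$ be a Radon measure on $(\Hn,d)$. Assume that the set $M$ of points where $\Theta^\alpha(\mu,\cdot)$ exists in $(0,\infty)$ satisfies $\mu(M)>0$. Then:
\begin{itemize}
\item[{\rm (i)}] $\alpha\in\{1,2,\ldots,2n+2\};$
\item[{\rm (ii)}] $\Tan_\alpha(\mu,x)$ contains a flat measure for $\mu$-almost every $x\in M$.
\end{itemize}
\end{theorem}

As in the Euclidean case \cite{P}, there is a quantitative version.

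\begin{theorem}\label{gap}
Let $n\geq 1$ and let $\alpha>0$ be a non-integer. There exists $\varepsilon=\varepsilon(n,\alpha)>0$ such that every Radon measure $\mu$ on $(\Hn,d)$ satisfies
\[
\Theta^{*\alpha}(\mu,x)\geq(1+\varepsilon)\,\Theta_*^\alpha(\mu,x)\quad\text{for $\mu$-almost every }x.
\]
\end{theorem}

A related argument appears in the study of sharp uncertainty principles. Huang, Krist\'aly and Zhao \cite{HKZ} consider an arbitrary measure on a Finsler manifold and test it against the radial families $e^{-s\rho^2}$ and $(s+\rho^{2-q})^{1/(2-p)}$, where $\rho$ is the distance from a point. The layer cake formula converts information on these integrals into the identity \eqref{uniform} at one centre, a device going back to Ledoux \cite{Le}. They then carry the identity to other centres, and conclude that the space is flat and the measure is the canonical one. We also use the layer cake formula, with the family $(1+s\rho^2)^{-\beta}$. In \cite{HKZ} the centre is moved by means of curvature comparison. Here it is moved by analytic continuation, which leads to the rigidity theorem below.

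For $r_0\in(0,\infty]$, let $\mathscr D(r_0)$ be the set of smooth functions $\psi:[0,\infty)\to\R$ which vanish near infinity and whose derivative has compact support in $(0,r_0^2)$. Given an $\alpha$-uniform measure $\nu$, set
\begin{equation}\label{fpsi}
f_\psi(x):=\int_{\Hn}\psi\big(d(x,y)^2\big)\,d\nu(y).
\end{equation}
By \eqref{uniform}, $f_\psi$ is constant on $\spt\nu$. We say that $x\in\spt\nu$ is \textit{stationary up to radius $r_0$} if $\partial_t^jf_\psi(x)=0$ for all $j\geq1$ and $\psi\in\mathscr D(r_0)$. When $r_0=\infty$, we simply call $x$ \textit{stationary}. We write $z(x)\in\R^{2n}$ for the first component of $x$, and call $\nu$ \textit{spread} if there is $\delta\in(0,1]$ such that
\begin{equation}\label{spread}
\max\big\{|z(y)-z(x)|:\ y\in\spt\nu\cap B(x,r)\big\}\geq\delta r,\qquad\forall x\in\spt\nu,\ r>0 .
\end{equation}

\begin{theorem}\label{rigid}
Let $\nu$ be a spread $\alpha$-uniform measure on $(\Hn,d)$. The following conditions are equivalent:
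\begin{itemize}
\item[{\rm (a)}] every point of $\spt\nu$ is stationary;
\item[{\rm (b)}] $\nu$ is invariant under translations by $Z;$
\item[{\rm (c)}] $\alpha>2$ and $\nu=\nu_0\otimes dt$, where $\nu_0$ is an $(\alpha-2)$-uniform measure on the Euclidean space $\R^{2n}$.
\end{itemize}
\end{theorem}

\begin{remark}
(i) To prove (a)$\Rightarrow$(b), we shift the centre of the ball of radius $r$ vertically by $ur^2$ and let $u\to-i\infty$. The gauge of the shifted balls, suitably normalized, converges to $|z|^2+it$. The first correction term has an expansion in the scale $1/\log|u|$, and the vanishing of all its coefficients forces the invariance of $\nu$.

(ii) The singularity of $d$ along $Z$ is handled by a dichotomy. If $x$ is not isolated in $\spt\nu\cap xZ$, then $x$ is stationary by Rolle's theorem. If it is isolated, then small spheres centred at $x$ meet $\spt\nu$ only at points where they are smooth.

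(iii) We do not prove the analogue of Preiss's rectifiability theorem; see the Problem at the end of Section \ref{sec4}.
\end{remark}

Section \ref{sec2} collects the facts we need on the distance $d$ and on uniform measures. Theorem \ref{rigid} is proved in Section \ref{sec3}, and Theorems \ref{main} and \ref{gap} in Section \ref{sec4}. The Appendix contains examples showing that the statements are optimal.

\section{Preliminaries}\label{sec2}

\subsection{The Carnot--Carath\'eodory distance}
The distance $d$ is the sub-Riemannian distance for which the left-invariant fields $\partial_{z_j}-2z_{n+j}\partial_t$ and $\partial_{z_{n+j}}+2z_j\partial_t$, $1\le j\le n$, are orthonormal. It is left-invariant, homogeneous under $\delta_r$, and satisfies $|z(x)-z(y)|\leq d(x,y)$. On $V\times\{0\}$, with $V$ isotropic, it coincides with the Euclidean distance.

We shall use the entire functions
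\[
A(\theta)=\frac{\sin^2\theta}{\theta^2},\qquad \Phi(\theta)=\frac{\theta-\sin\theta\cos\theta}{\theta^2},
\]
and their quotient $h=\Phi/A$. A direct computation gives
\begin{equation}\label{hprime}
h'(\theta)=\frac{2(\sin\theta-\theta\cos\theta)}{\sin^3\theta},\qquad \Big(\frac1A\Big)'(\theta)=\theta\,h'(\theta).
\end{equation}
In particular, $h$ is an increasing bijection of $(-\pi,\pi)$ onto $\R$.

The classical description of geodesics (see Gaveau \cite{G} and Beals, Gaveau and Greiner \cite{BGG}) says that $d(0,(z,t))^2=N(|z|^2,t)$, with $N$ determined as follows. For $a\geq0$ and $(a,t)\neq(0,0)$, there is a unique pair $(N,\theta)\in(0,\infty)\times[-\pi,\pi]$ such that
\begin{equation}\label{sphere}
a=N A(\theta),\qquad t=N\Phi(\theta).
\end{equation}
Throughout the paper we write
\[
w:=a+it .
\]
The function $N(a,t)$ is continuous, even in $t$, homogeneous of degree one, and comparable to $|w|$.

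\begin{lemma}\label{regular}
The function $(\rho,t)\mapsto N(\rho^2,t)$ on $\{\rho\geq0\}$ extends real-analytically to a neighbourhood of each point other than the origin. If $a>0$, then $\partial_tN=\theta$.
\end{lemma}

\begin{proof}
The analytic map $(L,\theta)\mapsto(L\sin\theta/\theta,\,L^2\Phi(\theta))$ has Jacobian $2L^2(\sin\theta-\theta\cos\theta)/\theta^3$. This is positive for $L>0$ and $|\theta|\leq\pi$, so the inverse function theorem gives the first claim. For fixed $a>0$ we have $N=a/A(\theta)$ and $t=a\,h(\theta)$, and the second claim follows from \eqref{hprime}.
\end{proof}

Hence $d(0,\cdot)$ is smooth outside $Z$. Moreover, for $\psi\in\mathscr D(\infty)$, all derivatives $\partial_t^j(\psi\circ N)$ are continuous and compactly supported on $\{a\geq 0\}$. Therefore the functions $\partial_t^jf_\psi$ exist and are continuous on all of $\Hn$.

\subsection{Uniform measures}

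\subsubsection{The Euclidean case} We use Marstrand's theorem in the following form; see \cite[Chapter 14]{Mat} or \cite{KP}.

\begin{theorem}\label{euclid}
Let $\nu_0$ be an $m$-uniform measure on a Euclidean space, $m>0$. Then $m$ is an integer. Moreover, at some point of its support, $\nu_0$ has a tangent measure which is a positive multiple of the Lebesgue measure on an $m$-dimensional linear subspace.
\end{theorem}

We also need Christensen's uniqueness theorem \cite[Theorem 3.4]{Mat}. It implies that two measures on $\Hn$ coincide if they have the same support and satisfy \eqref{uniform} with the same $\alpha$ and $c$.

\subsubsection{Uniform families} Let $\mathscr U_\alpha$ be the set of measures $\nu$ on $\Hn$ which satisfy \eqref{uniform} with $c=1$ and have $0\in\spt\nu$. This set is compact for weak convergence. If $\nu_j\to\nu$ in $\mathscr U_\alpha$, then $\spt\nu$ is the set of limits of sequences $y_j\in\spt\nu_j$. Both facts follow directly from \eqref{uniform}.

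A \textit{uniform family} is a non-empty closed set $\mathscr T\subset\mathscr U_\alpha$ such that $\nu_{y,r}\in\mathscr T$ for all $\nu\in\mathscr T$, $y\in\spt\nu$ and $r>0$. In particular, $\emptyset\neq\Tan_\alpha(\nu,y)\subset\mathscr T$ for such $\nu$ and $y$.

The next lemma is due to Preiss \cite{P} in Euclidean spaces; see Mattila \cite{Mat2} for groups with dilations. We include its short proof.

\begin{lemma}\label{tangent}
Let $\mu$ be a Radon measure on $\Hn$. For $\mu$-almost every $x$ with $0<\Theta_*^\alpha(\mu,x)\leq\Theta^{*\alpha}(\mu,x)<\infty$, the set $\Tan_\alpha(\mu,x)$ is non-empty and closed, and each of its elements $\nu$ satisfies $0\in\spt\nu$ and
\[
\nu_{y,r}\in\Tan_\alpha(\mu,x),\qquad \Theta_*^\alpha(\mu,x)\leq \frac{\nu(B(y,r))}{r^{\alpha}}\leq\Theta^{*\alpha}(\mu,x),\qquad \forall y\in\spt\nu,\ r>0 .
\]
\end{lemma}

\begin{proof}
Non-emptiness, closedness, and the bounds for $y=0$ follow from the definitions. It therefore suffices to show that $\nu_{y,r}\in\Tan_\alpha(\mu,x)$.

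Let $O$ run over a countable base of the weak topology, let $k\in\mathbb N$, and consider the closed sets
\[
S_{O,k}=\{x:\ \mu_{x,r}\notin O\ \text{ for all }r<1/k\}.
\]
By the upper density theorems \cite[2.10.19]{F}, for any Borel set $S$ one has $\mu(B(x,r)\setminus S)=o(r^\alpha)$ at $\mu$-almost every $x\in S$ with $\Theta^{*\alpha}(\mu,x)<\infty$. Fix $x$ which has this property for every set $S_{O,k}$ containing it.

Let $\mu_{x,r_j}\to\nu$ and $y\in\spt\nu$, and suppose that $\nu_{y,r}\notin\Tan_\alpha(\mu,x)$. Then $\nu_{y,r}\in O$ and $x\in S_{O,k}$ for some $O$ and $k$. By the choice of $x$, there are points $x_j\in S_{O,k}$ with $\delta_{1/r_j}(x^{-1}x_j)\to y$. Hence $\mu_{x_j,rr_j}\to\nu_{y,r}\in O$, which contradicts $x_j\in S_{O,k}$.
\end{proof}

\subsubsection{Mass near vertical lines} Let $\nu$ satisfy \eqref{uniform} with $c=1$, and let $x\in\spt\nu$. Denote by $\sigma_x$ the image of $\nu$ under the map
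\[
y\mapsto(a,t)=(|z|^2,t),\qquad\text{where }x^{-1}y=(z,t).
\]
We set $\kappa:=\alpha/2$ and fix an integer $\beta>\kappa$. Then
\begin{equation}\label{sigma}
\sigma_x(\{N\leq R\})=R^\kappa,\qquad f_\psi\big(x\,(0,\tau)\big)=\int\psi\big(N(a,t-\tau)\big)\,d\sigma_x .
\end{equation}
In particular, $(1+|w|)^{-\beta}$ is $\sigma_x$-integrable. A standard porosity argument gives more for spread measures.

\begin{lemma}\label{axis}
If $\nu$ is spread, then $\sigma_x(\{a=0\})=0$, and for some $\gamma>0$
\[
\int\Big(\frac{|w|}{a}\Big)^{\gamma}(1+|w|)^{-\beta}\,d\sigma_x<\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $x=0$. Let $q=\delta/20$, with $\delta$ from \eqref{spread}, and for $0<r\leq1$ put
\[
S(r)=\{y\in\spt\nu:\ d(0,y)\leq1+r,\ |z(y)|\leq r\}.
\]
Choose a maximal $r$-separated set $y_1,\ldots,y_k$ in $S(qr)$, so that $\nu(S(qr))\leq kr^\alpha$. By \eqref{spread}, there are points $y_i'\in\spt\nu\cap B(y_i,r/4)$ with $|z(y_i')|\geq\delta r/8$. The sets $\spt\nu\cap B(y_i',qr)$ are disjoint and lie in $S(r)\setminus S(qr)$. Hence
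\[
\nu(S(r))-\nu(S(qr))\geq k(qr)^\alpha\geq q^\alpha\nu(S(qr)).
\]
Iterating, and applying the result to the measures $\nu_{0,r}$, we find $C,\gamma_0>0$ such that
\[
\nu\big(\{y\in B(0,r):\ |z(y)|\leq\varepsilon r\}\big)\leq C\varepsilon^{\gamma_0}r^\alpha,\qquad\forall\varepsilon\in(0,1],\ r>0 .
\]
This proves the first claim. If $2\gamma<\gamma_0$, it also shows that the integral of $(|w|/a)^\gamma$ over $\{2^{j-1}<N\leq2^j\}$ is at most $C'2^{j\kappa}$. Since $0<\kappa<\beta$, we conclude by summing over $j\in\mathbb Z$.
\end{proof}

\section{Stationary uniform measures (proof of Theorem \ref{rigid})}\label{sec3}

Throughout this section, $\nu$ is a spread $\alpha$-uniform measure, normalized by $c=1$. The main step concerns a single point.

\begin{proposition}\label{onepoint}
If $x\in\spt\nu$ is stationary, then $\alpha>2$ and $\sigma_x$ is invariant under the translations $(a,t)\mapsto(a,t+\tau)$, $\tau\in\R$.
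\end{proposition}

In \S\ref{ss1}--\S\ref{ss3} we fix a stationary point $x$ and write $\sigma=\sigma_x$.

\subsection{Moving the centre}\label{ss1}
Apply Lemma \ref{regular} and the implicit function theorem on the compact arc $\{N=1\}$, and extend by homogeneity. We obtain $u_0>0$ such that the equation
\begin{equation}\label{Nu}
R=N(a,t-uR)
\end{equation}
has a solution $R=N_u(a,t)$ which is holomorphic in $|u|<u_0$, continuous and homogeneous of degree one in $(a,t)$, and satisfies $N_0=N$ and $|N_u-N|\leq N/2$. For real $u$, the set $\{N_u=r^2\}$ corresponds to the sphere of radius $r$ centred at $x\,(0,ur^2)$.

\begin{lemma}\label{move}
There is $c_0>0$ such that
\begin{equation}\label{identity}
\int(1+sN_u)^{-\beta}\,d\sigma=c_0\,s^{-\kappa},\qquad\forall s>0,\ |u|<u_0 .
\end{equation}
\end{lemma}

\begin{proof}
For $u=0$, the layer cake formula and \eqref{sigma} give \eqref{identity}, with
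\[
c_0=\kappa\int_0^\infty R^{\kappa-1}(1+R)^{-\beta}\,dR .
\]
The left side of \eqref{identity} is holomorphic in $u$. It remains to show that its derivatives vanish at $u=0$.

Let $\psi\in\mathscr D(\infty)$ and $j\geq1$, and define $\psi_j\in\mathscr D(\infty)$ by $\psi_j'(R)=R^j\psi'(R)$. The number $\tilde t=t-uN_u$ solves $\tilde t=t-uN(a,\tilde t)$, and $N_u=N(a,\tilde t)$. Differentiating with respect to real $u$, Lagrange's inversion formula yields
\[
\partial_u^j\big|_{u=0}\psi(N_u)=(-1)^j\partial_t^{j-1}\big(N^j\,\partial_t(\psi\circ N)\big)=(-1)^j\partial_t^j(\psi_j\circ N).
\]
Since $x$ is stationary, \eqref{sigma} gives
\begin{equation}\label{derivs}
\int\partial_u^j\big|_{u=0}\psi(N_u)\,d\sigma=0 .
\end{equation}
By the chain rule and homogeneity, the integrand equals $\sum_{i=1}^jc_{ij}N^i\psi^{(i)}(N)$, where the $c_{ij}$ are bounded functions independent of $\psi$.

Now let $\chi(R)=(1+sR)^{-\beta}$. Choose $\eta\in C_0^\infty(\R)$ equal to $1$ near $0$, and define $\chi_k\in\mathscr D(\infty)$ by $\chi_k'(R)=\chi'(R)\,\eta(k^{-1}\log R)$. For $i\geq1$, the functions $R^i\chi_k^{(i)}(R)$ converge pointwise to $R^i\chi^{(i)}(R)$ and are bounded by $C_i(1+R)^{-\beta}$. By dominated convergence, \eqref{derivs} also holds for $\chi$.
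\end{proof}

\subsection{Imaginary translations}\label{ss2}
We write $\Log$ for the principal logarithm. Consider the entire function
\begin{equation}\label{E}
E(\theta):=A(\theta)+i\Phi(\theta)=\frac{1+2i\theta-e^{2i\theta}}{2\theta^2}=2\int_0^1(1-v)e^{2iv\theta}\,dv .
\end{equation}
It satisfies $|E|\leq1$ on $\{\im\theta\geq0\}$, and $\re E=A\geq0$ on $\R$. By the maximum principle,
\begin{equation}\label{ReE}
\re E\geq0\quad\text{on }\{\im\theta\geq0\}.
\end{equation}
For $\im\theta>0$, put
\begin{equation}\label{logA}
\mathscr L(\theta):=-2i\theta+2\Log(1-e^{2i\theta})-2\Log(-2i\theta).
\end{equation}
Both arguments of $\Log$ have positive real part. One checks that $e^{\mathscr L}=A$, and that $\im\mathscr L(\theta)\to0$ when $\theta$ tends to a point of $(-\pi,\pi)$.

\begin{lemma}\label{continue}
Let $a>0$ and $t\in\R$. The function $U\mapsto N_{-iU}(a,t)$ extends holomorphically from $\{|U|<u_0,\ \re U>0\}$ to the half-plane $\{\re U>0\}$. There it is given by
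\begin{equation}\label{formula}
N_{-iU}(a,t)=\frac{w}{U+E(\theta_U)},
\end{equation}
where $\theta_U=\theta_U(a,t)$ satisfies $\im\theta_U>0$, $|\re\theta_U|<3\pi/2$ and
\begin{equation}\label{thetaU}
\mathscr L(\theta_U)=\Log\big(U+E(\theta_U)\big)-\Log(w/a).
\end{equation}
\end{lemma}

\begin{proof}
Consider the entire function
\[
G(\theta):=\frac wa A(\theta)-E(\theta)=i\Big(\frac ta A(\theta)-\Phi(\theta)\Big).
\]
It is purely imaginary on $\R$, and \eqref{hprime} gives
\begin{equation}\label{Gprime}
G'(\theta)=-i\,\frac{2(\sin\theta-\theta\cos\theta)}{\theta^2\sin\theta}\,\big(1-i\theta\,G(\theta)\big).
\end{equation}
Let $\theta_0=h^{-1}(t/a)\in(-\pi,\pi)$. Then $G(\theta_0)=0$ and $iG'(\theta_0)>0$. Hence $G$ is conformal on a small disc around $\theta_0$, and in this disc $\re G>0$ precisely when $\im\theta>0$. Let $\Omega$ be the component of $\{\im\theta>0,\ \re G>0\}$ which contains the upper half of the disc. We claim that $G$ maps $\Omega$ biholomorphically onto $\{\re U>0\}$.

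First, $G'\neq0$ on $\Omega$. Indeed, $\sin\theta-\theta\cos\theta$ has only real zeros, namely those of the Bessel function $J_{3/2}$. Moreover, $-i\theta$ and $G(\theta)$ both have positive real part on $\Omega$, so their product is not $-1$.

Next, $A=(G+E)/(w/a)$. By \eqref{ReE}, the numerator and the denominator have positive real part on $\Omega$. Therefore
\begin{equation}\label{branch}
\mathscr L=\Log(G+E)-\Log(w/a)\quad\text{on }\Omega,
\end{equation}
up to a constant in $2\pi i\mathbb Z$. The right side has imaginary part in $(-\pi,\pi)$, so letting $\theta\to\theta_0$ shows that the constant is zero. Comparing imaginary parts in \eqref{logA} and \eqref{branch}, we get $|\re\theta|<3\pi/2$ on $\Omega$.

Finally, let $\theta_j\in\Omega$ and suppose that $G(\theta_j)\to U$ with $\re U>0$. Then $A(\theta_j)$ is bounded. Since $\re\theta_j$ is bounded, so is $\im\theta_j$. Any limit point $\theta$ has $\re G(\theta)>0$; it is therefore not real, and belongs to $\Omega$. Thus $G:\Omega\to\{\re U>0\}$ is a proper local homeomorphism, hence a covering map. The half-plane is simply connected, so the claim follows.

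Set $\theta_U=(G|_\Omega)^{-1}(U)$. Then \eqref{thetaU} is \eqref{branch}, and $a/A(\theta_U)=w/(U+E(\theta_U))$. It remains to identify this function with $N_{-iU}$. For small real $u$, relations \eqref{sphere} and \eqref{Nu} provide $\theta$ close to $\theta_0$ with
\[
a=N_uA(\theta),\qquad t-uN_u=N_u\Phi(\theta).
\]
This means that $G(\theta)=iu$ and $N_u=a/A(\theta)$. By the identity theorem, \eqref{formula} holds for small $U$ with $\re U>0$, and hence on the whole half-disc.
\end{proof}

The function \eqref{formula} is Borel in $(a,t)$. Indeed, after a Cayley transform centred at a point of the half-disc, it is the sum of a power series whose coefficients are continuous in $(a,t)$. For $U$ in a compact subset of $\{\re U>0\}$, its modulus is comparable to $|w|$, and by \eqref{ReE} its argument stays away from $\pm\pi$. Since $\sigma(\{a=0\})=0$, the left side of \eqref{identity} is holomorphic in $U=iu$ on the whole half-plane. Taking $U>0$ and $s=\lambda U$, we obtain
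\begin{equation}\label{master}
\int\Big(1+\frac{\lambda w}{1+E(\theta_U)/U}\Big)^{-\beta}d\sigma=c_0(\lambda U)^{-\kappa},\qquad\forall\lambda>0,\ U>0 .
\end{equation}

\subsection{Expansion at infinity}\label{ss3}
We now let $U\to\infty$ in \eqref{master}.

\begin{lemma}\label{moments}
One has $\kappa>1$, and
\begin{equation}\label{amoments}
\int a^j(1+\lambda w)^{-\beta-j}\,d\sigma=0,\qquad\forall\lambda>0,\ j=0,1,2,\ldots
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda>0$ and set
\[
\chi(w)=(1+\lambda w)^{-\beta},\qquad d\mathfrak m=w\chi'(w)\,d\sigma,\qquad \ell=\Log(w/a).
\]
Note that $\re\ell\geq0$ and $|\im\ell|<\pi/2$. By Lemma \ref{axis}, $\mathfrak m$ is a finite complex measure and
\begin{equation}\label{expmoment}
\int e^{\gamma|\ell|}\,d|\mathfrak m|<\infty .
\end{equation}

\textit{Step 1: the first two orders.} For $|\eta|\leq1/2$, the function $\eta\mapsto\chi(w/(1+\eta))$ is holomorphic and bounded by $C(1+|w|)^{-\beta}$. By Cauchy's estimates, \eqref{master} becomes
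\[
\int\chi(w)\,d\sigma-\frac{J(U)}U=c_0(\lambda U)^{-\kappa}+O(U^{-2}),\qquad\text{where }J(U):=\int E(\theta_U)\,d\mathfrak m .
\]
Since $J$ is bounded, we get $\int\chi\,d\sigma=0$. This is \eqref{amoments} for $j=0$. Consequently,
\begin{equation}\label{J}
J(U)=-c_0\lambda^{-\kappa}U^{1-\kappa}+O(U^{-1}).
\end{equation}

\textit{Step 2: the behaviour of $E(\theta_U)$.} In the variable $\zeta=-2i\theta$, formulas \eqref{E} and \eqref{logA} read
\[
E=\frac2\zeta-\frac{2(1-e^{-\zeta})}{\zeta^2},\qquad \mathscr L=\zeta+2\Log(1-e^{-\zeta})-2\Log\zeta .
\]
Let $C_1$ be large. On the convex set $\Sigma=\{|\arg\zeta|<\pi/3,\ \re\zeta>C_1\}$ we have $|d\mathscr L/d\zeta-1|<1/2$, so $\mathscr L$ is injective there. Since $\mathscr L=\zeta+O(\log|\zeta|)$, Rouch\'e's theorem shows that $\mathscr L(\Sigma)$ contains a set $\{|\arg\xi|<\pi/4,\ \re\xi>C_2\}$. On the latter set, $g:=E\circ\mathscr L^{-1}$ is holomorphic and $\xi g(\xi)\to2$ as $\xi\to\infty$. By Cauchy's estimates, for every $j\geq0$,
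\begin{equation}\label{gj}
g^{(j)}(\xi)=\frac{2(-1)^jj!+o(1)}{\xi^{j+1}}\quad\text{as }\xi\to\infty,\ |\arg\xi|\leq\pi/8 .
\end{equation}

Let $L=\log U$ be large, and consider a point $(a,t)$ with $\re\ell\leq L/2$. By \eqref{thetaU},
\[
\mathscr L(\theta_U)=L-\ell+O(U^{-1}).
\]
Hence $|A(\theta_U)|\geq\frac12U^{1/2}$. As $|\re\theta_U|<3\pi/2$, it follows that $-2i\theta_U\in\Sigma$. Therefore $E(\theta_U)=g(L-\ell)+O(U^{-1})$. By Taylor's formula and \eqref{gj}, for each fixed $j$,
\[
E(\theta_U)=\sum_{k=0}^j\frac{g^{(k)}(L)}{k!}(-\ell)^k+O\big(|\ell|^{j+1}L^{-j-2}\big)+O(U^{-1}),
\]
uniformly on $\{\re\ell\leq L/2\}$. By \eqref{expmoment}, the integral of any power of $1+|\ell|$ over $\{\re\ell>L/2\}$, with respect to $|\mathfrak m|$, is $O(e^{-\gamma L/4})$. Writing $M_k=\int\ell^k\,d\mathfrak m$ and using $|E|\leq1$, we conclude that
\begin{equation}\label{Jexp}
J(U)=\sum_{k=0}^j\frac{(-1)^kg^{(k)}(L)}{k!}\,M_k+O(L^{-j-2}).
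\end{equation}

\textit{Step 3: comparison of the two expansions.} For $j=0$, \eqref{Jexp} shows that $J(U)\to0$. Since $c_0>0$, relation \eqref{J} forces $\kappa>1$. Then \eqref{J} shows that $J(U)$ decays exponentially in $L$. If $M_j$ were the first non-zero moment, \eqref{gj} and \eqref{Jexp} would give $L^{j+1}J(U)\to2M_j\neq0$. Hence $M_j=0$ for every $j\geq0$.

By \eqref{expmoment}, the function $\xi\mapsto\int e^{\xi\ell}\,d\mathfrak m$ is holomorphic on $\{\re\xi<\gamma\}$. All its derivatives vanish at $0$, so it is identically zero. At $\xi=-j$, with $j\geq1$, this says that
\[
\int a^jw^{1-j}(1+\lambda w)^{-\beta-1}\,d\sigma=0 .
\]
The identity holds for every $\lambda>0$. Since $a\leq|w|$, we may differentiate it $j-1$ times with respect to $\lambda$ under the integral sign, and this gives \eqref{amoments}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onepoint}]
By Lemma \ref{moments}, $\alpha=2\kappa>2$. For $\lambda>0$, the function $c\mapsto\int(1+ca+i\lambda t)^{-\beta}d\sigma$ is holomorphic on $\{\re c>0\}$. By \eqref{amoments} it vanishes to infinite order at $c=\lambda$, hence identically. Rescaling the parameters, we get
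\[
\int(b+ca+it)^{-\beta}\,d\sigma=0,\qquad\forall b,c>0 .
\]
By analytic continuation in $b$, this also holds for $b=1-i\tau$, $\tau\in\R$.

Let $\vartheta\in C_0^\infty(0,\infty)$. Choose a Schwartz function $\varphi$ such that
\[
\frac{\xi^{\beta-1}e^{-\xi}}{\Gamma(\beta)}\int_\R\varphi(\tau)e^{i\xi\tau}\,d\tau=\vartheta(\xi),\qquad\xi>0 .
\]
Multiply the previous identity by $\varphi(\tau)$, integrate in $\tau$, and use $Y^{-\beta}=\Gamma(\beta)^{-1}\int_0^\infty\xi^{\beta-1}e^{-\xi Y}d\xi$ for $\re Y>0$. We obtain
\[
\int\Big(\int_0^\infty\vartheta(\xi)e^{-\xi(ca+it)}\,d\xi\Big)d\sigma=0,\qquad\forall c>0 .
\]
Now replace $\vartheta(\xi)$ by $\xi\,\vartheta(\xi)\,\eta(c\xi)$, where $\eta\in C_0^\infty(0,\infty)$, and integrate with respect to $c$. Letting $\eta$ tend to a Dirac mass, we find
\[
\int e^{-ca}\,\widehat\vartheta(t)\,d\sigma=0,\qquad\forall c>0,\qquad\text{where }\widehat\vartheta(t)=\int_0^\infty\vartheta(\xi)e^{-i\xi t}\,d\xi .
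\]

Let $\sigma^c$ be the image of $e^{-ca}\sigma$ under $(a,t)\mapsto t$. A set $\{|z|\leq\rho,\ |t-\tau|\leq1\}$ has diameter at most $C(1+\rho)$, so \eqref{uniform} shows that $\sigma^c([\tau-1,\tau+1])$ is bounded in $\tau$. We have proved that the Fourier transform of $\sigma^c$ vanishes on $(0,\infty)$. Since $\sigma^c$ is real, this transform is supported at $0$. Thus $\sigma^c$ has a polynomial density, which is bounded and therefore constant. This holds for all $c>0$, and the injectivity of the Laplace transform completes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{rigid}]
The implication (c)$\Rightarrow$(b) is clear. If (b) holds, then $f_\psi$ does not depend on $t$, which gives (a).

(a)$\Rightarrow$(b) Let $x\in\spt\nu$ and $\tau\in\R$. By Proposition \ref{onepoint}, $\nu(B(x\,(0,\tau),r))=r^\alpha$ for every $r>0$. Hence $\spt\nu$ is invariant under $Z$. A translate of $\nu$ by an element of $Z$ is thus $\alpha$-uniform, with the same support and the same constant as $\nu$. By Christensen's theorem it equals $\nu$.

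(b)$\Rightarrow$(c) We have $\nu=\nu_0\otimes dt$ for a Radon measure $\nu_0$ on $\R^{2n}$. Since (a) holds, $\kappa>1$ by Proposition \ref{onepoint}. Fix $z_0\in\spt\nu_0$ and let $x=(z_0,0)$. Then $\sigma_x=\sigma_0\otimes dt$, where $\sigma_0$ is the image of $\nu_0$ under $z\mapsto|z-z_0|^2$. By Lemma \ref{axis}, $\sigma_0(\{0\})=0$.

For $v\in(0,1)$, let $\theta(v)\in(0,\pi)$ be the solution of $A(\theta)=v$. By Lemma \ref{regular}, the image of $dt$ under $N(a,\cdot)$ has density $2/\theta(a/R)$ on $\{R>a\}$. Therefore \eqref{sigma} gives
\[
\int_{(0,R)}\frac{2\,d\sigma_0(a)}{\theta(a/R)}=\kappa R^{\kappa-1}\quad\text{for a.e. }R>0 .
\]
Let $\varsigma$ be the image of $a^{1-\kappa}\sigma_0$ under $a\mapsto\log a$. The last identity reads $K*\varsigma=\kappa$ almost everywhere, where
\[
K(\xi)=\frac{2e^{-(\kappa-1)\xi}}{\theta(e^{-\xi})}\ \text{ for }\xi>0,\qquad K(\xi)=0\ \text{ for }\xi\leq0 .
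\]
The function $K$ is positive and strictly decreasing on $(0,\infty)$. It is integrable, because $\theta(e^{-\xi})\sim\sqrt{3\xi}$ as $\xi\to0$. Hence $\int_0^\infty K(\xi)\sin(\lambda\xi)\,d\xi>0$ for $\lambda>0$, and the Fourier transform of $K$ has no real zeros. The identity $K*\varsigma=\kappa$ also shows that $\varsigma$ is uniformly bounded on unit intervals.

Wiener's theorem \cite[Chapter 9]{R} states that, for an integrable $K$ whose Fourier transform has no real zeros, the only bounded solution of $K*b=0$ is $b=0$. Apply it to the mollifications of $\varsigma-\kappa\|K\|_{L^1}^{-1}d\xi$. It follows that $\sigma_0=\kappa\|K\|_{L^1}^{-1}a^{\kappa-2}\,da$. Thus the Euclidean ball with centre $z_0$ and radius $\rho$ has $\nu_0$-measure $C_\alpha\rho^{\alpha-2}$, where $C_\alpha$ does not depend on $z_0$.
\end{proof}

\section{The density theorem (proof of Theorems \ref{main} and \ref{gap})}\label{sec4}

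Both theorems will follow from the next result.

\begin{proposition}\label{family}
Every uniform family $\mathscr T\subset\mathscr U_\alpha$ contains a flat measure. In particular, if such a family exists, then $\alpha\in\{1,\ldots,2n+2\}$.
\end{proposition}

As in Marstrand's original argument, we begin by reducing the dimension. Choose a linear subspace $H\subset\R^{2n}$ of least dimension such that
\[
\mathscr T_H:=\{\nu\in\mathscr T:\ \spt\nu\subset H\times\R\}\neq\emptyset .
\]
Since $H\times\R$ is a homogeneous subgroup, $\mathscr T_H$ is a uniform family. By minimality,
\begin{equation}\label{span}
z(\spt\nu)\ \text{ spans }H,\qquad\forall\nu\in\mathscr T_H .
\end{equation}
We call $\mathscr T_H$ \textit{horizontal} if $H$ is isotropic and some member of $\mathscr T_H$ is supported in $H\times\{0\}$.

\begin{lemma}\label{graph}
Let $\nu\in\mathscr T_H$ and $x\in\spt\nu$. Suppose that $\varphi$ is smooth on a neighbourhood $W$ of $x$, constant on $W\cap\spt\nu$, and that $\partial_t\varphi(x)\neq0$. Then $\mathscr T_H$ is horizontal.
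\end{lemma}

\begin{proof}
By Taylor's formula,
\[
\varphi\big(x\,\delta_r(z,t)\big)-\varphi(x)=r\Lambda(z)+r^2\big(Q(z)+ct\big)+O(r^3)
\]
locally uniformly in $(z,t)$, where $\Lambda$ is linear, $Q$ is quadratic and $c=\partial_t\varphi(x)\neq0$. Let $\nu'=\lim\nu_{x,r_j}\in\mathscr T_H$ be a tangent measure at $x$. Each point of $\spt\nu'$ is a limit of points $(z_j,t_j)\in H\times\R$ at which the left side vanishes for $r=r_j$. Dividing by $r_j$, we see that $\Lambda=0$ on $z(\spt\nu')$. By \eqref{span}, $\Lambda=0$ on $H$. We may now divide by $r_j^2$, and we find a symmetric bilinear form $B$ such that
\[
\spt\nu'\subset\{(z,t):\ z\in H,\ t=B(z,z)\}.
\]

Repeat the first-order argument for the measure $\nu'$ and the function $t-B(z,z)$, at an arbitrary point $(z_0,t_0)\in\spt\nu'$. The linear term is now $2\omega(z_0,z)-2B(z_0,z)$, and it must vanish for $z\in H$. By \eqref{span}, $\omega=B$ on $H\times H$. One of these forms is antisymmetric and the other is symmetric, so both vanish on $H\times H$. Hence $H$ is isotropic and $\spt\nu'\subset H\times\{0\}$.
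\end{proof}

\begin{lemma}\label{stationary}
If $\mathscr T_H$ is not horizontal, then it contains a measure for which every point of the support is stationary.
\end{lemma}

\begin{proof}
Fix $\nu\in\mathscr T_H$. We claim that each $x\in\spt\nu$ is stationary up to some positive radius.

\textit{Case 1: $x$ is not isolated in $\spt\nu\cap xZ$.} Let $\psi\in\mathscr D(\infty)$. The smooth function $\tau\mapsto f_\psi(x\,(0,\tau))-f_\psi(x)$ vanishes along a sequence of non-zero numbers tending to $0$. By Rolle's theorem, all its derivatives vanish at $0$.

\textit{Case 2: $\spt\nu\cap xZ\cap B(x,r_0)=\{x\}$ for some $r_0>0$.} Let $\psi\in\mathscr D(r_0)$. For every $y\in\spt\nu$, either $z(y)\neq z(x)$, or $\psi$ is constant near $d(x,y)^2$. In both cases the integrand in \eqref{fpsi} is smooth near $(x,y)$. By compactness, $f_\psi$ is smooth on an open neighbourhood $W$ of $x$.

Suppose that some $\partial_t^jf_\psi$, $j\geq1$, does not vanish identically on $W\cap\spt\nu$, and take the least such $j$. Then $\varphi=\partial_t^{j-1}f_\psi$ is constant on $W\cap\spt\nu$, while $\partial_t\varphi\neq0$ at some point of this set. By Lemma \ref{graph}, $\mathscr T_H$ is horizontal, a contradiction. The claim is proved.

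Let $S_k$ be the set of points of $\spt\nu$ which are stationary up to radius $1/k$. These sets cover $\spt\nu$, and they are closed because the functions $\partial_t^jf_\psi$ are continuous. By Baire's theorem, some $S_k$ has an interior point $x$ relative to $\spt\nu$.

Let $\nu'=\lim\nu_{x,r_i}\in\mathscr T_H$ be a tangent measure at $x$. Each $y\in\spt\nu'$ is a limit of points $y_i\in\spt\nu_{x,r_i}$. For large $i$, the point $y_i$ is stationary for $\nu_{x,r_i}$ up to radius $1/(kr_i)$, and this radius tends to infinity. The kernels $\partial_t^j(\psi\circ N)$ are continuous and compactly supported, so we can pass to the limit. Thus $y$ is stationary for $\nu'$.
\end{proof}

\begin{lemma}\label{isspread}
If $H\neq\{0\}$, then every measure in $\mathscr T_H$ is spread.
\end{lemma}

\begin{proof}
Otherwise, after translating and dilating, we find $\nu_j\in\mathscr T_H$ with $\spt\nu_j\cap B(0,1)\subset\{|z|\leq1/j\}$. Near $0$, the support of a limit of these measures is contained in $Z$. A tangent measure of this limit at $0$ belongs to $\mathscr T_H$ and is supported in $Z$, contrary to \eqref{span}.
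\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
We distinguish three cases.

\textit{Case 1: $H=\{0\}$.} On $Z$ the distance is $\sqrt{\pi|t-t'|}$, so a measure in $\mathscr T_H$ is $(\alpha/2)$-uniform on the Euclidean line. By Theorem \ref{euclid}, $\alpha=2$ and some tangent measure is a Haar measure of $Z$.

\textit{Case 2: $\mathscr T_H$ is horizontal.} Some member of $\mathscr T_H$ is an $\alpha$-uniform measure on the Euclidean space $H\times\{0\}$. By Theorem \ref{euclid}, one of its tangent measures is a Haar measure of $V\times\{0\}$, where $V\subset H$ and $\dim V=\alpha$.

\textit{Case 3: $H\neq\{0\}$ and $\mathscr T_H$ is not horizontal.} By Lemmas \ref{stationary} and \ref{isspread} and Theorem \ref{rigid}, $\mathscr T_H$ contains a measure $\nu=\nu_0\otimes dt$, where $\nu_0$ is $(\alpha-2)$-uniform on $\R^{2n}$. For $z_0\in\spt\nu_0$, the measure $\nu_{(z_0,0),r}$ is the product of $dt$ with the Euclidean rescaling of $\nu_0$ at $z_0$. By Theorem \ref{euclid}, some tangent measure of $\nu$ is a Haar measure of $V\times\R$, where $\dim V=\alpha-2$.

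In each case the flat measure belongs to $\mathscr T$, and $\alpha$ is an integer between $1$ and $2n+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{tangent}, for $\mu$-almost every $x\in M$ the set
\[
\big\{\nu/\Theta^\alpha(\mu,x):\ \nu\in\Tan_\alpha(\mu,x)\big\}
\]
is a uniform family. Both assertions follow from Proposition \ref{family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Suppose that the assertion fails for every $\varepsilon=1/j$. The inequality $\Theta^{*\alpha}<(1+1/j)\Theta_*^\alpha$ implies that both densities are positive and finite. Lemma \ref{tangent} then provides measures $\nu_j$ with $0\in\spt\nu_j$ and
\[
r^\alpha\leq\nu_j(B(y,r))\leq(1+1/j)\,r^\alpha,\qquad\forall y\in\spt\nu_j,\ r>0 .
\]
A subsequence converges weakly to an $\alpha$-uniform measure. By Theorem \ref{main}, $\alpha$ is an integer, a contradiction.
\end{proof}

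Theorem \ref{main} gives one flat tangent measure at almost every point. The analogue of Preiss's theorem would require more.

\medskip
\noindent\textbf{Problem.} \textit{Under the assumptions of Theorem \ref{main}, is every element of $\Tan_\alpha(\mu,x)$ flat for $\mu$-almost every $x\in M$?}

\section{Appendix}\label{sec5}

The first example shows that no value can be removed from Theorem \ref{main}(i). The second shows that condition (c) of Theorem \ref{rigid} cannot be strengthened to flatness.

\begin{example}
A flat measure is invariant under its own subgroup and homogeneous under dilations, so it is uniform. Horizontal lines give $\alpha=1$. The subgroups $V\times\R$, with $0\leq\dim V\leq2n$, give $\alpha=2,\ldots,2n+2$.
\end{example}

\begin{example}
The three-dimensional Hausdorff measure $\nu_0$ on the cone $\{z_1^2+z_2^2+z_3^2=z_4^2\}\subset\R^4$ is $3$-uniform; see \cite{P,KoP}. Let $\nu=\nu_0\otimes dt$ on $\mathbb H^2$. With $\theta(v)$ as in the proof of Theorem \ref{rigid}, we have, for every $(z_0,t_0)\in\spt\nu$,
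\[
\nu\big(B((z_0,t_0),r)\big)=\int_{\{|z-z_0|<r\}}2r^2\,\Phi\Big(\theta\Big(\frac{|z-z_0|^2}{r^2}\Big)\Big)\,d\nu_0(z)=c\,r^5 .
\]
Thus $\nu$ is $5$-uniform and invariant under $Z$. It is spread, because the cone is a union of lines and these lift to horizontal lines in $\spt\nu$. However, it is not flat.
\end{example}

\end{document}
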